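\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{%
 {\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}

\newcommand{\bp}{{\mathbb P}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\bq}{{\mathbb Q}}
\newcommand{\br}{{\mathbb R}}
\newcommand{\ba}{{\mathbb A}}
\newcommand{\s}{\mathcal}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{Spec}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

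\begin{document}

\title[The relative Cassels-Tate dual exact sequence]{The relative
Cassels-Tate dual exact sequence for zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Cassels-Tate dual exact sequence for zero-cycles on
fibrations into rationally connected varieties over a number field.
The base is an arbitrary smooth projective variety, and nothing is
assumed about its arithmetic. As a consequence, the fibration theorem
of Harpaz and Wittenberg holds over every base up to a finite group,
and this group vanishes under an explicit condition on Brauer groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $X$ be a smooth, projective and
geometrically irreducible variety over $K$. For an abelian group $A$,
write $A_{\wedge}=\varprojlim_{n}A/n$ and
$A^{D}=\mathrm{Hom}(A,\bq/\bz)$. For a place $v$ of $K$, let
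$\CH_{0}'(X_{v})$ be the Chow group of zero-cycles of
$X_{v}=X\otimes K_{v}$ if $v$ is finite, and its quotient by the norms
from $\overline{K}_{v}$ if $v$ is infinite. Evaluation of Brauer
classes gives a complex
\begin{equation}
\CH_{0}(X)_{\wedge}\ra\prod_{\text{all $v$}}\CH_{0}'(X_{v})_{\wedge}
\ra\Br(X)^{D}.
\end{equation}
We denote its homology by $\s H(X)$, and we say that $X$ {\it
satisfies} (E) if $\s H(X)=0$. Colliot-Th\'el\`ene, Sansuc, Kato and
Saito conjectured that every $X$ satisfies (E); see [22, \S1.1] for
this formulation. For a curve, (1) is essentially the Cassels-Tate
dual exact sequence of the Jacobian, and it is exact if the
Tate-Shafarevich group is finite [18]. The Cassels-Tate sequence was
extended to 1-motives by Harari and Szamuely [6]. Gonz\'alez-Avil\'es
and Tan [4] then obtained a version which needs no finiteness
hypothesis.

In higher dimension, the main tool for proving (E) is the fibration
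method, which goes back to Salberger [20]. Building on [22], Harpaz and
Wittenberg [7, Corollary 8.4] showed that (E) passes from the base and
the fibres of a fibration into rationally connected varieties to its
total space, provided the base is birational to a curve, a projective
space or a product of the two. Liang treated some fibrations over
rationally connected bases, and some products, starting from
hypotheses on rational points [13], [14]. For a general base the
following difficulty arises. A zero-cycle on the base may be rationally
trivial over $K_{v}$ only because of curves which are not defined over
$K$ and which do not move.

Here we treat an arbitrary base. In the spirit of [4], we first prove
an exact sequence which is independent of any conjecture about the
base. Throughout the paper, $f\colon X\ra Y$ is a dominant morphism of
smooth, projective, geometrically irreducible $K$-varieties with
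$\dim Y\geq1$, whose geometric generic fibre is rationally connected.
We consider the following hypothesis on the fibres.

\begin{itemize}
\item[(F)] There is a dense open $U_{0}\subset Y$ over which $f$ is
smooth and such that $X_{t}$ satisfies (E) for every finite extension
$L/K$ and every $t\in U_{0}(L)$.
\end{itemize}
It holds, for example, when these fibres are birational to homogeneous
spaces of connected linear groups [8, Th\'eor\`eme A].

We say that $f$ satisfies (B) if there exist a dense open $U\subset Y$
over which $f$ is smooth, a finite subgroup $B\subset\Br(f^{-1}U)$ and
a connected finite \'etale cover $U'\ra U$ with the following two
properties.
\begin{itemize}
\item[(B1)] If $L/K$ is finite, $t\in U(L)$ and $U'_{t}$ is connected,
then $B$ maps onto $\Br(X_{t})/\Br(L)$.
\item[(B2)] Let $\beta\in B$, and let $\chi_{\Delta}\in
H^{1}(K(\Delta),\bq/\bz)$ be given for each prime divisor $\Delta$ of
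$Y$ outside $U$. Suppose that $\partial_{E}\beta=m_{E}\chi_{\Delta}$
for each prime divisor $E$ of $X$ dominating such a $\Delta$, where
$m_{E}$ is the multiplicity of $E$ in $f^{*}\Delta$. Then there is
$\gamma\in\Br(U)$ with residues $\chi_{\Delta}$ such that
$\beta-f^{*}\gamma\in\Br(X)$.
\end{itemize}
Finally, set
$$
\Sel(f)=\Big\{(y,(z_{v}))\in\CH_{0}(Y)\times\prod_{\text{all $v$}}
\CH_{0}'(X_{v})\ :\ f_{*}z_{v}=y\ \text{ for all }v\Big\}.
$$
We call $(y,(z_{v}))$ {\it global modulo $n$} if there is
$x\in\CH_{0}(X)$ such that $f_{*}x=y$ and $x=z_{v}$ in
$\CH_{0}'(X_{v})/n$ for every $v$. Let $\overline{\CH_{0}(X)}$ be the
subgroup of the pairs which are global modulo every $n$.

\begin{theorem} {\rm (The relative Cassels-Tate dual exact
sequence).} Assume {\rm (F)}. Then $\overline{\CH_{0}(X)}$ has finite
index in $\Sel(f)$. If $f$ also satisfies {\rm (B)}, then the sequence
$$
0\ra\overline{\CH_{0}(X)}\ra\Sel(f)\ra
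\big(\Br(X)/f^{*}\Br(Y)\big)^{D}
$$
is exact.
\end{theorem}

The variety $Y$ may be of general type, and neither the finite
generation of $\CH_{0}(Y)$ nor the finiteness of a Tate-Shafarevich
group is used. From Theorem 1.1 we deduce

\begin{theorem} {\rm (The fibration theorem over an arbitrary base).}
Assume {\rm (F)}, and assume that $Y$ satisfies {\rm (E)}. Then
$\s H(X)$ is finite. If $f$ also satisfies {\rm (B)}, then $X$
satisfies {\rm (E)}.
\end{theorem}

Condition (B) holds for products, for quadric bundles of rank at least
$3$ in codimension one, and for conic bundles with irreducible
discriminant (Corollary 5.6). Theorem 1.2 also reduces (E) for torsors
under semiabelian varieties to the case of abelian varieties
(Corollary 5.7). Condition (B) cannot be dropped from Theorem 1.1 for
all bases (Remark 5.8). It should be unnecessary in Theorem 1.2, but we
have not been able to remove it.

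The main new ingredient is Proposition 3.1. It shows that a zero-cycle
which is rationally trivial over $K_{v}$ becomes {\it divisible by $n$}
on a suitable smooth complete intersection curve. This is an open
condition, and complete intersections satisfy weak approximation.

Several other ideas are borrowed. Lemmas 2.1 and 2.2 adapt [22, \S2].
The local model at a node in \S3 is that of an admissible cyclic cover.
Generalized Jacobians were brought into the fibration method in [7],
and the construction of an integral closed point in \S4 follows
Moret-Bailly [16].

\section{Preliminaries}

Let $F$ be a local field of characteristic $0$. A zero-cycle on a
smooth $F$-variety is {\it perturbed} by writing it as a sum of closed
points with coefficients $\pm1$ and moving each of them slightly among
the points with values in its residue field. On a smooth projective
variety, a small perturbation does not change the class in $\CH_{0}/n$
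[22, Lemme 1.8]. It does not change the value of a given Brauer class
either.

Let $T$ be a smooth, projective, geometrically irreducible curve of
genus $g_{T}$ over a field $F$ of characteristic $0$. Let $M\subset T$
be a nonempty finite reduced subscheme and $T^{\circ}=T\setminus M$.
Set
$$
\Pic(T,M)=Z_{0}(T^{\circ})\big/\{\dv\varphi:\varphi|_{M}=1\}.
$$
This is the group of $F$-points of a smooth group scheme whose identity
component is the generalized Jacobian. By Riemann-Roch, the map from
$\Sym^{d}T^{\circ}$ to this scheme is smooth if
$d\geq2g_{T}+\deg M$, and every class of sufficiently large degree
contains an effective divisor avoiding a given finite set. If $F$ is
local, then $n\Pic(T,M)$ is open.

For $\chi\in H^{1}(M,\bq/\bz)$ and $a\in\s O(M)^{*}$, let
$\langle\chi,a\rangle\in\Br(F)$ be the corestriction of the cup
product. We choose the sign so that the reciprocity law on $T$ reads
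\begin{equation}
\gamma(\dv\varphi)=\langle\partial\gamma,\varphi|_{M}\rangle
\end{equation}
for $\gamma\in\Br(T^{\circ})$ and $\varphi$ invertible along $M$.

A {\it Hilbert subset} of a curve over $K$ is the set of closed points
of a dense open subset over which finitely many given connected finite
\'etale covers have connected fibres. We use Hilbert's irreducibility
theorem in the following form [21, \S\S3.5--3.6]. Given a thin subset
$\Theta$ of $K^{d}$ and a finite set $S$ of places, there are a finite
set $S'$ of finite places, disjoint from $S$, and a nonempty open subset
of $\prod_{v\in S'}\s O_{v}^{d}$ which does not meet $\Theta$.

By [5], every fibre of a fibration into rationally connected varieties
over a curve, with smooth total space, has a component of multiplicity
one. Restricting $f$ to a general curve, we see that every prime
divisor of $Y$ is dominated by a prime divisor $E$ with $m_{E}=1$.

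\begin{lemma} There exist an integer $N\geq1$ and a correspondence $s$
from $Y$ to $X$ such that $f_{*}s=N$ on $\CH_{0}(Y_{F})$ and $sf_{*}=N$
on $\CH_{0}(X_{F})$, for every field $F\supset K$. The fibres of $f$
over its smooth locus in $Y$ have zero-cycles of degree $N$.
\end{lemma}
\begin{proof} (Cf. [1]) Let $x$ be a closed point of the generic fibre
$X_{\eta}$, of degree $d$, and let $\xi$ be the tautological
$K(X)$-point of $X_{\eta}$. Since $X_{\eta}$ is rationally connected,
$d\xi-x\in\CH_{0}(X_{\eta}\otimes K(X))$ is killed by some $e\geq1$. Put
$N=de$ and let $s$ be $e$ times the closure of $x$. The correspondences
$f_{*}s-N$ and $sf_{*}-N$ vanish over the generic points of $Y$ and $X$
respectively. By the moving lemma they act trivially on zero-cycles.
The last assertion follows by specializing $ex$.
\end{proof}

\begin{lemma} There is a finite set of places $S_{0}$, containing the
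infinite ones, such that $f_{*}\colon\CH_{0}(X_{v})/n\ra
\CH_{0}(Y_{v})/n$ is bijective for all $v\notin S_{0}$ and all $n$.
\end{lemma}
\begin{proof} By Lemma 2.1 we may assume that $n$ is a power of a prime
dividing $N$. Let $v\nmid N$ be a place at which $f$ extends to a
morphism of smooth projective models, and let $k$ be its residue field.
Specialization $\CH_{0}(X_{v})/n\ra\CH_{0}(X_{k})/n$ is bijective [19,
Corollary 0.10], and $\CH_{0}(X_{k})/n=H^{1}(X_{k},\bz/n)^{D}$ by
unramified class field theory [9]. The same holds for $Y$. Further, $f$
induces an isomorphism of fundamental groups over $\overline K$ [11,
Theorem 5.2]. Smooth proper base change and the Hochschild-Serre
spectral sequence now give $H^{1}(Y_{k},\bz/n)=H^{1}(X_{k},\bz/n)$.
\end{proof}

\section{Approximation of local rational equivalences}

Fix a very ample line bundle $\s O_{Y}(1)$ and integers $r\geq1$,
$n\geq2$. For $k\geq r+1$, let $H=\s O_{Y}(1)\boxtimes\s O(1)$ on
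$Y\times\bp^{k}$, and let $o_{1},\dots,o_{r}$ be the first $r$
coordinate points of $\bp^{k}$. A {\it curve of type $(k,m,m')$} is a
smooth complete intersection curve in $Y\times\bp^{k}$ cut out by
$\dim Y+k-2$ sections of $H^{m}$ and one section of $H^{m'}$.

\begin{proposition} Let $F$ be a completion of $K$. For $1\leq i\leq
r$, let $Z_{i}$ be a nonempty finite set of closed points of $Y_{F}$,
and let $c_{i}$ be a zero-cycle supported in $Z_{i}$ which is
rationally trivial on $Y_{F}$. If $k$, $m$ and $m'$ are successively
chosen to be sufficiently large multiples of $n$, then there is a curve
$T$ of type $(k,m,m')$ over $F$ which contains every $Z_{i}\times
o_{i}$ and satisfies $c_{i}\times o_{i}\in n\Pic(T)$ for every $i$.
\end{proposition}
\begin{proof} {\it Step 1: a nodal curve.} Fix $i$. Write $c_{i}$ as
the push-forward of $\dv\varphi$, where $\varphi$ is a rational
function on a smooth projective curve $C$ mapping to $Y_{F}$. The curve
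$C$ may be disconnected. Every rational function on a curve is a product
of functions with only simple zeros and poles. After repeating
components of $C$, we may therefore assume that $\varphi$ has only
simple zeros and poles. Enlarge $Z_{i}$ so that it contains their
images.

For $y\in Z_{i}$, let $L_{y}$ be the projective line over $F(y)$,
mapping to $y$. Glue each zero or pole $e$ of $\varphi$ above $y$ to a
closed point of $L_{y}\setminus\{\infty\}$ with residue field $F(e)$,
using distinct points for distinct $e$. We obtain a nodal curve
$\Gamma_{i}$ with a map to $Y_{F}$. Call the points $\infty\in L_{y}$
its {\it marked points}. The divisor
$$
c_{i}(y)\cdot\infty-\sum_{e\mapsto y}\mathrm{ord}_{e}(\varphi)\cdot e
$$
on $L_{y}$ has degree zero, so it is principal. Thus $\varphi$ extends
to a rational function on $\Gamma_{i}$ which has a simple zero on one
branch and a simple pole on the other branch at each node, and whose
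divisor on the smooth locus is $c_{i}$, placed at the marked points.
Let $\Gamma$ be the disjoint union of the $\Gamma_{i}$, let
$\nu\colon\Gamma\ra Y_{F}$ be the natural map, and let $\Phi$ be the
resulting rational function on $\Gamma$.

\smallskip

{\it Step 2: an embedding.} Let $\s A$ be a sufficiently ample line
bundle on $\Gamma$ and set
$$
\s L=\nu^{*}\omega_{Y}\otimes\omega_{\Gamma}^{-1}\otimes\s A^{n}.
$$
For each $i$, take a section of $\s L$ which is nonzero at the marked
points of $\Gamma_{i}$ and vanishes at the other marked points. Add to
these $r$ sections a basis of the sections vanishing at all marked
points, and pad the list with zeros. For any large $k$ this defines a
map $\Gamma\ra\bp^{k}$ which sends the marked points of $\Gamma_{i}$ to
$o_{i}$. It separates tangent vectors, and the only distinct geometric
points that it identifies are marked points of the same $\Gamma_{i}$.
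These are separated by $\nu$. Hence $\Gamma$ embeds in
$Y_{F}\times\bp^{k}$, with marked points $\bigcup Z_{i}\times o_{i}$.

Since $\Gamma$ is nodal, for large $m$ it lies on a smooth complete
intersection surface $\Sigma$ cut out by sections of $H^{m}$ [10,
Theorem 7]. By adjunction,
$$
\s O_{\Sigma}(-\Gamma)|_{\Gamma}=\omega_{\Gamma}^{-1}\otimes
\nu^{*}\omega_{Y}\otimes\s L^{-k-1}\otimes H^{(\dim Y+k-2)m}.
$$
As $n$ divides $k$ and $m$, our choice of $\s L$ makes this bundle an
$n$-th power $\s M_{0}^{n}$. So $H^{m'}(-\Gamma)|_{\Gamma}=\s M^{n}$,
where $\s M=\s M_{0}\otimes H^{m'/n}$.

\smallskip

{\it Step 3: the residual curve.} Choose a section $b$ of a line bundle
on $\Gamma$, nonzero on each component, such that $\Phi b^{n}$ is
regular. The equation $w^{n}=\Phi b^{n}$ defines a finite flat cover
$\pi\colon\widetilde\Gamma\ra\Gamma$ of degree $n$. For large $m'$ the
bundle $\pi^{*}\s M$ is very ample. A general section of it has simple
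zeros, avoids any given finite set, and vanishes at no two points of
the same geometric fibre of $\pi$. Its norm is therefore a section of
$\s M^{n}$ with simple zeros, which are distinct from the nodes, the
marked points and the zeros of $b$. Each of these zeros $q$ lifts to an
$F(q)$-point of $\widetilde\Gamma$, so that
\begin{equation}
\Phi(q)\in F(q)^{*n}.
\end{equation}
For large $m'$, this section of $\s M^{n}$ extends to a section $\rho$
of $H^{m'}(-\Gamma)$ on $\Sigma$ whose zero locus $R$ is smooth. Then
$T_{0}=\Gamma\cup R$ is a nodal curve, defined in $\Sigma$ by a section
$\sigma$ of $H^{m'}$, and (3) holds for every $q\in\Gamma\cap R$.

\smallskip

{\it Step 4: smoothing.} At each node $e$ of $\Gamma$, choose formal
coordinates $x,y$ on $\Sigma$ such that the two branches are the axes,
with $\Phi=x$ on $\{y=0\}$ and $\Phi=1/y$ on $\{x=0\}$. For large $m'$
there is a section $\tau$ of $H^{m'}$ on $\Sigma$, with smooth zero
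locus, which vanishes at the marked points and has prescribed nonzero
values at these nodes. We prescribe the values so that
$\sigma/\tau=uxy$ with $u(e)=1$. Consider
$$
\s T=\{\sigma=\delta^{n}\tau\}\subset\Sigma\times\spec F[[\delta]].
$$
Its special fibre is $T_{0}$ and its generic fibre is smooth. The
marked points define constant horizontal divisors in its smooth locus,
so we may regard $c_{i}$ as a relative Cartier divisor on $\s T$. After
replacing $y$ by $uy$, the completed local ring of $\s T$ at $e$ is
$$
F(e)[[x,y,\delta]]/(xy-\delta^{n}),
$$
and the restrictions of $\Phi$ to the two branches are $(x,u/y)$.

The element $h_{e}=(x-\delta)^{n}/x$ lies in this ring, and its
restrictions to the two branches are $(x^{n-1},(-1)^{n}y)$. It
therefore defines a relative Cartier divisor $D_{e}$ on $\s T$, finite
over $F[[\delta]]$. On the generic fibre, $D_{e}$ is $n$ times the point
$x=\delta$. On the special fibre,
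\begin{equation}
h_{e}\Phi=(x,-1)^{n}\cdot(1,u),
\end{equation}
and $(1,u)$ is a unit at $e$.

Let $\Phi_{i}$ be the rational function on $T_{0}$ which equals $\Phi$
on $\Gamma_{i}$ and $1$ on all other components. Let $D_{i}$ be the sum
of the $D_{e}$ over the nodes of $\Gamma_{i}$. The Cartier divisor
$$
(c_{i}-D_{i})|_{T_{0}}-\dv\Phi_{i}
$$
is supported at the nodes of $T_{0}$. By (3) and (4), it is $n$ times a
Cartier divisor at each of them. Thus the class of $c_{i}-D_{i}$
vanishes in $H^{2}(T_{0},\mu_{n})$. By proper base change it vanishes
in $H^{2}(\s T,\mu_{n})$, so $c_{i}-D_{i}\in n\Pic(\s T)$. Restricting
to the generic fibre, we obtain a curve with the required properties
over $F((\delta))$.

This curve and the linear equivalences in question are defined over a
finitely generated $F$-subalgebra of $F((\delta))$, over which we may
assume the curve to be smooth. Such an algebra has an $F$-point,
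because $F$ is a large field [17, Proposition 1.1]. Specializing gives
$T$.
\end{proof}

Let $U\subset Y$ be a dense open subset over which $f$ is smooth, and
let $\Delta_{1},\dots,\Delta_{h}$ be the prime divisors of $Y$ outside
$U$. Suppose that we are given connected finite \'etale covers $U'$ of
a dense open subset of $U$, and $\Delta_{j}'$ of a smooth dense open
subset $\Delta_{j}^{\circ}$ of each $\Delta_{j}$. We call a morphism
$T\ra Y$ from a smooth, projective, geometrically irreducible curve over
$K$ {\it general} if
\begin{itemize}
\item $X\times_{Y}T$ is smooth and $U'\times_{Y}T$ is nonempty and
connected;
\item the inverse image of $Y\setminus U$ consists of distinct closed
points $p_{1},\dots,p_{h}$, and $T$ meets $\Delta_{j}^{\circ}$
transversally at $p_{j}$;
\item the fibre of $\Delta_{j}'$ over $\spec K(p_{j})$ is connected for
each $j$.
\end{itemize}

\begin{proposition} Let $S$ be a finite set of places. For $1\leq i\leq
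r$ and $v\in S$, let $y_{i}\in Z_{0}(U)$ and $z_{i,v}\in
Z_{0}(f^{-1}U_{v})$ be such that $f_{*}z_{i,v}=y_{i}$ in
$\CH_{0}(Y_{v})$. Then there exist a general curve $T\ra Y$, zero-cycles
$y_{i}'$ on $T$, and zero-cycles $z_{i,v}'$ on $(X\times_{Y}T)_{v}$, all
lying over $U$, such that $y'_{i}$ pushes forward to $y_{i}$, and
$$
z_{i,v}'=z_{i,v}\ \text{ in }\CH_{0}(X_{v})/n,\qquad
z_{i,v}'=y_{i}'\ \text{ in }\Pic(T_{v})/n
$$
after push-forward.
\end{proposition}
\begin{proof} Apply Proposition 3.1, for each $v\in S$, to the cycles
$f_{*}z_{i,v}-y_{i}$, with $Z_{i}$ containing the support of $y_{i}$
and the image of the support of $z_{i,v}$. We may use the same
$(k,m,m')$ for all $v\in S$. Put $y_{i}'=y_{i}\times o_{i}$. Let $P$ be
the affine $K$-space of tuples of equations of this type which vanish on
the supports of the $y_{i}'$. We have obtained points $a_{v}\in
P(K_{v})$ defining smooth curves.

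Since $f$ is smooth over $U$, the implicit function theorem deforms
$z_{i,v}\times o_{i}$ to a cycle $z_{i,v}'$ above the curve $T_{a}$,
for all $a\in P(K_{v})$ close to $a_{v}$. The first congruence holds by
continuity. For large $d$, the morphism $(A,A')\mapsto n(A-A')$ from
$\Sym^{d}\times\Sym^{d}$ of the universal smooth curve to its relative
Picard scheme is smooth. Hence the second congruence, which holds for
$a=a_{v}$, holds for $a$ close to $a_{v}$.

By weak approximation and Hilbert's theorem, it remains to check that
$T_{a}$ is general for all $a\in P(K)$ outside a thin set. For large
$m$ and $m'$, our linear systems define embeddings away from their base
points, and these points lie over $U$. The conditions on smoothness,
transversality and $U'$, and the avoidance of subsets of codimension two
outside $U$, then follow from Bertini's theorems. The incidence variety
in $P\times\Delta_{j}'\times\bp^{k}$ is a vector bundle over
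$\Delta_{j}'\times\bp^{k}$, hence irreducible, and it is generically
finite over $P$. Its fibre over $a$ is therefore a single point for $a$
outside a thin set.
\end{proof}

\section{Adelic zero-cycles on a closed fibre}

In this section, $T$ is a smooth, projective, geometrically irreducible
curve over $K$ and $g\colon W\ra T$ is a fibration into rationally
connected varieties, with $W$ smooth and projective. Let $M\subset T$ be
a nonempty finite reduced subscheme such that $g$ is smooth over
$T^{\circ}=T\setminus M$, and put $W^{\circ}=g^{-1}T^{\circ}$. We do
not assume that $T$ satisfies (E).

Let $\Lambda$ be the group of pairs
$(\beta,\chi)\in\Br(W^{\circ})\times H^{1}(M,\bq/\bz)$ such that
$\partial_{E}\beta=m_{E}\chi_{p}$ for every $p\in M$ and every
component $E$ of $W_{p}$, of multiplicity $m_{E}$.

An {\it adelic lifting} of $y\in Z_{0}(T^{\circ})$ is a family
$(z_{v},\varphi_{v})$, with $z_{v}\in Z_{0}(W^{\circ}_{v})$ and
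$\varphi_{v}\in K_{v}(T)^{*}$, such that
$g_{*}z_{v}=y+\dv\varphi_{v}$ for all $v$. For almost all $v$ we require
that $\varphi_{v}=1$ and that $z_{v}$ lie over a fixed finite subset of
$T^{\circ}$. Adelic liftings form a group. Each of them defines a
character
$$
I(\beta,\chi)=\sum_{\text{all $v$}}\inv_{v}\big(\beta(z_{v})-
\langle\chi,\varphi_{v}|_{M}\rangle\big)
$$
of $\Br(W^{\circ})\times H^{1}(M,\bq/\bz)$. By (2) and global
reciprocity,
\begin{equation}
I(g^{*}\gamma,\partial\gamma)=0\qquad\text{for all }
\gamma\in\Br(T^{\circ}).
\end{equation}

For the rest of this section, fix a finite subgroup
$B\subset\Br(W^{\circ})$ and an adelic lifting of $y$ such that
\begin{equation}
I(\beta,\chi)=0\qquad\text{for all $(\beta,\chi)\in\Lambda$ with
$\beta\in B$}.
\end{equation}

\begin{lemma} Let $n\geq1$. After replacing $y$ and the $z_{v}$ by
rationally equivalent cycles on $T$ and $W_{v}$, still lying over
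$T^{\circ}$, we may assume the following.
\begin{itemize}
\item[(a)] For $\beta\in B$, we have $\beta(z_{v})=0$ for almost all
$v$, and $\sum_{v}\inv_{v}\beta(z_{v})=0$.
\item[(b)] $g_{*}z_{v}=y$ in $\Pic(T_{v},M_{v})/n$ for all $v$.
\end{itemize}
\end{lemma}
\begin{proof} Let $q$ be a closed point of the smooth locus of
$(W_{p})_{\rm red}$, where $p\in M$, and let $E$ be the component which
contains it. Define
$$
r_{q}\colon B\times H^{1}(M,\bq/\bz)\ra H^{1}(K(q),\bq/\bz),\quad
(\beta,\chi)\mapsto(\partial_{E}\beta)(q)-m_{E}\chi_{p}.
$$
If we take one point $q$ on a component of multiplicity one above each
$p$, the common kernel of the $r_{q}$ is finite. An element of this
kernel which does not belong to $\Lambda$ has nonzero image under some
other $r_{q}$, by Hilbert's theorem. So there is a finite set $Q$ of
points such that the kernel of $(r_{q})_{q\in Q}$ lies in $\Lambda$.

By (6), the restriction of $I$ to $B\times H^{1}(M,\bq/\bz)$ is induced
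by a character of $\bigoplus_{q\in Q}H^{1}(K(q),\bq/\bz)$. The Artin
map of a number field is surjective. Hence there are id\`eles
$b_{q}=(b_{q,v})$ of the fields $K(q)$ such that, on this subgroup,
$$
I=-\sum_{q\in Q}\sum_{\text{all $v$}}\inv_{v}\langle
r_{q}(-),b_{q,v}\rangle.
$$

For each $q\in Q$, choose a smooth irreducible projective curve
$C\subset W$ through $q$, transversal to $E$ at $q$. Choose
$\psi_{v}\in K_{v}(C)^{*}$ with value $b_{q,v}$ at $q$ and value $1$ at
the other points of $C$ above $M$. Replace $(z_{v},\varphi_{v})$ by
$(z_{v}+\dv\psi_{v},\,\varphi_{v}N_{C/T}\psi_{v})$. By (2), this adds
$\langle(\partial_{E}\beta)(q),b_{q,v}\rangle$ to $\beta(z_{v})$, and
this term is zero for almost all $v$. Since $C\ra T$ has ramification
index $m_{E}$ at $q$, the value $\varphi_{v}(p)$ is multiplied by
$N_{K(q)/K(p)}(b_{q,v})^{m_{E}}$. Once this has been done for all $q$,
the family $a=(\varphi_{v}|_{M})$ is still an id\`ele, and the sum which
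defines $I$ vanishes on all of $B\times H^{1}(M,\bq/\bz)$.

Taking $\chi=0$ gives (a). Taking $\beta=0$ shows that the class of $a$
lies in the kernel of the Artin map, which is a divisible group. Thus
$a=c\,e^{n}$, where $c\in\s O(M)^{*}$ and $e$ is an id\`ele. Choose
$\varphi\in K(T)^{*}$ with $\varphi|_{M}=c$ and replace $y$ by
$y+\dv\varphi$. This gives (b).
\end{proof}

\begin{proposition} Let $S$ be a finite set of places, let $n\geq1$,
and let $\s U$ be a Hilbert subset of $T^{\circ}$. There exist
$t\in\s U$, with $t=y$ in $\Pic(T)/n$, and zero-cycles $u_{w}$ of degree
one on $W_{t}\otimes K(t)_{w}$, for all places $w$ of $K(t)$, such that
$(u_{w})$ is orthogonal to $B$ and
$$
\sum_{w\mid v}u_{w}=z_{v}\quad\text{in }\CH_{0}'(W_{v})/n\quad
\text{for all }v\in S.
$$
\end{proposition}
\begin{proof} We may assume that $n$ kills $B$. Let $d$ be the degree
of a multisection of $g$. Apply Lemma 4.1 with $nd$ in place of $n$.
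Choose an effective divisor $A\neq0$ on $T^{\circ}$ whose support
contains that of $y$. Enlarge $S$ so that it contains the infinite
places and the following hold outside $S$. We have $\beta(z_{v})=0$ for
all $\beta\in B$. The curve $T$ has a smooth projective model $\s T$ in
which the closures of $A$ and $M$ are disjoint. Over the complement
$\s T^{\circ}$ of the closure of $M$, the morphism $g$ extends to a
smooth projective morphism $\s W^{\circ}\ra\s T^{\circ}$ with
geometrically irreducible fibres. The classes of $B$ extend to
$\s W^{\circ}$.

For a large integer $j$, consider the effective divisor $D=y+ndjA$ and
the affine $K$-space
$$
V=\{\sigma\in H^{0}(T,\s O(D)):\sigma|_{M}=1\}.
$$
For $\sigma\in V$, let $t_{\sigma}=D+\dv\sigma$. This is an effective
divisor on $T^{\circ}$.

\smallskip

{\it Step 1: the places in $S$.} Let $v\in S$. Adding $nd$ times a
cycle to $z_{v}$, or perturbing $z_{v}$, affects neither the statement
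nor the conclusions of Lemma 4.1. We may thus assume that $z_{v}$ is
effective and that $g_{*}z_{v}$ is reduced, of degree at least
$2g_{T}+\deg M$. If $v$ is real, we also assume that $g_{*}z_{v}$ has at
least $2g_{T}+\deg M$ nonreal closed points. Since $j$ is large, Lemma
4.1(b) gives
$$
D=g_{*}z_{v}+nd\,e_{v}\quad\text{in }\Pic(T_{v},M_{v}),
$$
with $e_{v}$ effective and disjoint from $g_{*}z_{v}$. Write
$de_{v}=g_{*}w_{v}$ with $w_{v}$ effective. Perturb $nw_{v}$ into a
cycle $w_{v}'$ such that $g_{*}w_{v}'$ is reduced. This causes a small
error in $\Pic(T_{v},M_{v})$. We can correct it by perturbing $z_{v}$,
because $g$ and the Abel-Jacobi map are smooth.

We obtain $\sigma_{v}\in V(K_{v})$ such that $t_{\sigma_{v}}$ is reduced
and equal to $g_{*}u_{v}$, where $u_{v}$ is effective, has the class of
$z_{v}$ in $\CH_{0}(W_{v})/n$, and gives the same values on $B$ as
$z_{v}$. By the implicit function theorem, every $\sigma$ in some open
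neighbourhood $\Omega_{v}$ of $\sigma_{v}$ has the same property.

\smallskip

{\it Step 2: the places outside $S$.} For $v\notin S$, let $\Omega_{v}$
be the set of $\sigma\in V(K_{v})$ which extend to sections of
$\s O(D)$ on $\s T\otimes\s O_{v}$. For such $\sigma$, the closure of
$t_{\sigma}$ lies in $\s T^{\circ}$. By the Lang-Weil estimates and
Hensel's lemma, the fibre of $g$ over each point of $t_{\sigma}$ has a
zero-cycle of degree one. The classes of $B$ vanish on it.

The universal divisor in $V\times T^{\circ}$ is finite over $V$ and is
an affine space bundle over $T^{\circ}$. It remains irreducible after
pull-back by any irreducible cover of an open subset of $T^{\circ}$.
Hence $t_{\sigma}$ is a closed point belonging to $\s U$ for all
$\sigma\in V(K)$ outside a thin set. We shrink finitely many of the
$\Omega_{v}$ with $v\notin S$ so as to exclude this thin set.

\smallskip

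{\it Step 3: one infinite place.} Fix an infinite place $v_{0}$. We
enlarge $\Omega_{v_{0}}$ so that it contains a translate of every
compact subset of $V(K_{v_{0}})$. If $v_{0}$ is complex, there is no
condition at $v_{0}$ and we take the whole space.

Suppose that $v_{0}$ is real. Around the real points of
$t_{\sigma_{v_{0}}}$, choose disjoint open arcs $J_{i}\subset
T^{\circ}(\br)$ over which $g$ has continuous sections through the
points of $u_{v_{0}}$. Let $\Omega_{v_{0}}$ consist of those $\sigma$
for which $\sigma/\sigma_{v_{0}}>0$ on $T(\br)\setminus\bigcup J_{i}$.
If $\sigma\in\Omega_{v_{0}}$ and $t_{\sigma}$ is reduced, then
$t_{\sigma}$ has an odd number of points in each $J_{i}$ and no other
real point. Lift its real points by the chosen sections, and its nonreal
points arbitrarily. The resulting cycle has the class of $u_{v_{0}}$ in
$\CH_{0}'(W_{v_{0}})$ and gives the same values on $B$.

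Write the nonreal part of $t_{\sigma_{v_{0}}}$ as
$\mathfrak a+\overline{\mathfrak a}$ over $\mathbb C$. The bundle
$\s O(\mathfrak a-M)$ is globally generated. Let $h_{1},\dots,h_{l}$ be
a basis of its sections and put $\psi=\sum h_{i}\overline{h_{i}}$. Then
$\psi$ vanishes on $M$ and is positive on $T(\br)\setminus M$, and
$\psi\sigma_{v_{0}}$ is a section of $\s O(D)$. Let $\s K\subset V(\br)$
be compact. For $\sigma\in\s K$, the function $\sigma/\sigma_{v_{0}}$
equals $1$ on $M$, so it is positive on a neighbourhood of $M(\br)$
which does not depend on $\sigma$. It follows that
$\s K+\lambda\psi\sigma_{v_{0}}\subset\Omega_{v_{0}}$ for large
$\lambda>0$, as desired.

\smallskip

{\it Step 4: strong approximation.} Put $\Omega=\prod_{v\neq
v_{0}}\Omega_{v}$, and take $1$ as the origin of $V$. By strong
approximation, $V(K_{v_{0}})\times\Omega$ maps onto the compact group
$V(\ba_{K})/V(K)$. Hence so does $\s K\times\Omega$ for some compact
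$\s K$, and so does each of its translates. By Step 3, there exists
$\sigma\in V(K)$ lying in $\Omega_{v_{0}}\times\Omega$. Take
$t=t_{\sigma}$, with the local cycles constructed above. They are
orthogonal to $B$ by Lemma 4.1(a).
\end{proof}

\section{The relative Cassels-Tate dual exact sequence}

We return to $f\colon X\ra Y$. Let $U\subset Y$ be a dense open subset
over which $f$ is smooth. For a general curve $T\ra Y$, we apply the
notation of \S4 to $W=X\times_{Y}T$ and to any nonempty $M$ containing
$p_{1},\dots,p_{h}$. Shrinking the $\Delta_{j}^{\circ}$, we may assume
that the components of $W_{p_{j}}$ are the components of the fibres
$E_{p_{j}}$ of the divisors $E$ dominating $\Delta_{j}$, with the same
multiplicities, and that $W$ is transversal to $E$ at their generic
points.

\begin{lemma} There is a constant $c$, depending only on $f$ and $U$,
such that the subgroup
$\{(g^{*}\gamma,\partial\gamma):\gamma\in\Br(T^{\circ})\}$ has index at
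most $c$ in $\Lambda$ for every general $T$ and every $M$.
\end{lemma}
\begin{proof} The order of $\Br(W_{\eta})/\Br(K(T))$ is at most
$$
\#H^{1}(K(T),\Pic W_{\bar\eta})\cdot\#\Br(W_{\bar\eta}).
$$
The second factor is finite and independent of $T$. The first is
bounded, since the Galois group acts on the lattice $\Pic W_{\bar\eta}$
through a subgroup of the finite monodromy group of $f$ over $U$.

Now let $(\beta,\chi)\in\Lambda$ with $\beta=g^{*}\gamma$ and
$\gamma\in\Br(K(T))$. The fibres over $T^{\circ}$ are geometrically
integral, so $\gamma\in\Br(T^{\circ})$. Subtracting
$(g^{*}\gamma,\partial\gamma)$, we may assume that $\beta=0$. Then
$\chi_{p}$ dies on a component of multiplicity one of $W_{p}$. The
number of possibilities for $\chi_{p}$ is thus at most the number of
geometric components of $W_{p}$. This number is bounded in terms of
$f$, and it equals $1$ unless $p$ is one of $p_{1},\dots,p_{h}$.
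\end{proof}

\begin{lemma} Let $B\subset\Br(f^{-1}U)$ be finite. The covers
$\Delta_{j}'$ can be chosen so that the following holds for every
general $T$. If $\beta\in B$ and $(\beta|_{W^{\circ}},\chi)\in\Lambda$,
then there are characters $\chi_{\Delta_{j}}$ which satisfy the
hypothesis of {\rm (B2)} for $\beta$ and specialize to the
$\chi_{p_{j}}$. Moreover $\chi_{p}=0$ at the other points of $M$.
\end{lemma}
\begin{proof} The last assertion is clear. Fix $\Delta=\Delta_{j}$ and
$p=p_{j}$. For each $E$ dominating $\Delta$, let $\widetilde E\ra
E^{\circ}$ be the connected abelian \'etale cover, of a dense open
subset of $E$, cut out by $\partial_{E}B$. Shrink $\Delta^{\circ}$ so
that each $E^{\circ}$ is smooth over it and dense in the fibres of $E$,
and so that the geometric components of the fibres of $\widetilde E$
form a locally constant sheaf. Take for $\Delta'$ a Galois cover of
$\Delta^{\circ}$, with group $G$, which trivializes these sheaves.

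If $m_{E}=1$, then $\chi_{p}$ agrees with $\partial_{E}\beta$ on
$E^{\circ}_{p}$. It therefore dies on $\widetilde E_{p}$, and hence on
$\Delta'_{p}$. Since $\Delta'_{p}$ is connected, $\chi_{p}$ is the
specialization of a character $\chi_{\Delta}$ of $G$. For any $E$, the
character $\partial_{E}\beta-m_{E}\chi_{\Delta}$ is trivialized by a
connected component of $\widetilde E\times_{\Delta^{\circ}}\Delta'$.
This Galois cover of $E^{\circ}$ remains connected above $p$, because
the Galois group of $K(p)$ maps onto $G$. The character vanishes on
$E^{\circ}_{p}$, so it is zero.
\end{proof}

We can now prove Theorem 1.1.

\begin{theorem} Assume {\rm (F)}. Then $\overline{\CH_{0}(X)}$ has index
at most $c$ in $\Sel(f)$. Under {\rm (B)}, it is the subgroup of the
pairs which are orthogonal to $\Br(X)$.
\end{theorem}
\begin{proof} Fix $n\geq2$ and elements $(y_{i},(z_{i,v}))$ of
$\Sel(f)$, for $1\leq i\leq r$. Represent them by cycles lying over
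$U$. At the infinite places, modify $z_{i,v}$ by a norm so that
$f_{*}z_{i,v}=y_{i}$ in $\CH_{0}(Y_{v})$. Let $S\supset S_{0}$ be a
finite set outside which the fibres over the supports of the $y_{i}$
have local zero-cycles of degree one.

Apply Proposition 3.2 with $nN$ in place of $n$. We choose $T$ so that
its image meets $U_{0}$. For $v\in S$ we have
$$
g_{*}z_{i,v}'=y_{i}'+\dv\varphi_{i,v}+nNe_{i,v},
$$
where $e_{i,v}$ lies over $U$. By Lemma 2.1, $Ne_{i,v}$ lifts to a cycle
on $W_{v}$. Subtract $n$ times this cycle from $z_{i,v}'$. For $v\notin
S$, put $\varphi_{i,v}=1$ and let $z_{i,v}'$ be a lift of $y_{i}'$ lying
over its support. By Lemma 2.2, $z_{i,v}'=z_{i,v}$ in
$\CH_{0}'(X_{v})/n$ for {\it every} $v$. For any choice of $M$, we can
move these cycles off $M$ by rational equivalences, and so we obtain
adelic liftings. Let $I_{i}$ be their characters.

{\it Claim.} Let $B_{W}\subset\Br(W^{\circ})$ be a finite subgroup which
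maps onto $\Br(W_{t})/\Br(K(t))$ for all $t$ in a Hilbert subset. If an
integral linear combination of the $I_{i}$ satisfies (6) for $B_{W}$,
then the corresponding combination $(y,(z_{v}))\in\Sel(f)$ is global
modulo $n$.

Indeed, apply Proposition 4.2 with $nN$ in place of $n$, taking $t$ in
this Hilbert subset and above $U_{0}$. The family $(u_{w})$ is
orthogonal to $B_{W}$ and has degree one at every place. It is therefore
orthogonal to $\Br(W_{t})$. By (F), some element of $\CH_{0}(W_{t})$ is
congruent to $u_{w}$ modulo $nN$ for all $w$. Its degree is congruent to
$1$ modulo $nN$. Its image $x\in\CH_{0}(X)$ thus satisfies
$f_{*}x=y+nNy^{*}$ for some $y^{*}$, and $x=z_{v}$ in
$\CH_{0}'(X_{v})/n$ for $v\in S$. The class $x-n\,s(y^{*})$ satisfies
the same congruences and lies over $y$. By Lemma 2.2, the congruences
then hold at every place. This proves the claim.

\smallskip

For the first assertion of the theorem, take $r=c+1$. Choose $M$ and
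$B_{W}$ so that $B_{W}$ maps onto $\Br(W_{\eta})/\Br(K(T))$. Since $T$
is a curve and $W_{\eta}$ is rationally connected, $B_{W}$ then maps
onto $\Br(W_{t})/\Br(K(t))$ for all $t$ in a Hilbert subset [7,
Proposition 4.1]. By (5) and Lemma 5.1, two of the $I_{i}$ agree on
$\Lambda$. By the claim, the difference of the two corresponding
elements of $\Sel(f)$ is global modulo $n$. As $n$ runs through the
factorials, the same pair of indices occurs infinitely often. So any
$c+1$ elements of $\Sel(f)$ include two whose difference lies in
$\overline{\CH_{0}(X)}$.

Now assume (B), and use the open set $U$, the group $B$ and the cover
$U'$ which it provides. Since $\Br(X)$ is torsion, it is orthogonal to
$\overline{\CH_{0}(X)}$. Conversely, let $(y,(z_{v}))\in\Sel(f)$ be
orthogonal to $\Br(X)$. Only finitely many families
$(\beta,(\chi_{\Delta}))$ satisfy the hypothesis of (B2), because each
$\Delta$ is dominated by a divisor of multiplicity one. For each of
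them, fix $\gamma$ as in (B2) and put
$\alpha=\beta-f^{*}\gamma\in\Br(X)$. It suffices to treat integers $n$
which kill all these classes $\alpha$.

Carry out the above construction with $r=1$ and with the covers of
Lemma 5.2, and let $B_{W}$ be the restriction of $B$. By (B1), it is a
subgroup of the kind required in the claim. Let $\beta\in B$ and
$(\beta|_{W^{\circ}},\chi)\in\Lambda$. By Lemma 5.2, this pair equals
$(\alpha,0)+(g^{*}\gamma,\partial\gamma)$ for one of the chosen pairs
$\alpha,\gamma$, restricted to $W$ and $T$. Hence, by (5),
$$
I(\beta,\chi)=\sum_{\text{all $v$}}\inv_{v}\alpha(z_{v}')=
\sum_{\text{all $v$}}\inv_{v}\alpha(z_{v})=0.
$$
The claim now shows that $(y,(z_{v}))$ is global modulo $n$.
\end{proof}

Projecting $\Sel(f)$ to $\CH_{0}(Y)$, we obtain the finiteness of a
Tate-Shafarevich group attached to $f$.

\begin{corollary} Assume {\rm (F)}. Then the kernel of
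$$
\CH_{0}(Y)/f_{*}\CH_{0}(X)\ra\prod_{{\rm all}\,v}
\CH_{0}'(Y_{v})/f_{*}\CH_{0}'(X_{v})
$$
is finite.\qed
\end{corollary}

The next statement contains Theorem 1.2. Passing to the completions in
(1) requires some care, since the groups $\CH_{0}(Y)/n$ are not known to
be finite.

\begin{theorem} Assume {\rm (F)}, and assume that $Y$ satisfies
{\rm (E)}. Then $\s H(X)$ has order at most $c$, and it vanishes under
{\rm (B)}.
\end{theorem}
\begin{proof} Put $\Pi=\prod_{v}\CH_{0}'(X_{v})_{\wedge}$. We first show
that there is an integer $m\geq1$ with the following property:
\begin{equation}
\text{if $a\in mN\Pi$ and $f_{*}a=0$, then $a$ comes from
$\CH_{0}(X)_{\wedge}$.}
\end{equation}
For each prime $\ell$, the $\ell$-torsion of $\Br(X_{v})$ is a quotient
of the finite group $H^{2}(X_{v},\mu_{\ell})$. Hence the pro-$\ell$ part
of $\prod_{v\in S_{0}}\Br(X_{v})^{D}$ is a finitely generated
$\bz_{\ell}$-module, and so is its image $Q_{\ell}$ in $\Br(X)^{D}$. Let
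$m$ kill the torsion subgroup of $Q_{\ell}$ for every $\ell\mid N$.

An element $a$ as in (7) is killed by $N$ and is supported on $S_{0}$,
by Lemmas 2.1 and 2.2. We may therefore write $a=mNb$, where $b$ is
supported on $S_{0}$ and has trivial $\ell$-adic component for every
$\ell\nmid N$. Since $b$ is torsion, $mb$ is orthogonal to $\Br(X)$. By
(E) for $Y$, the element $f_{*}(mb)$ comes from $\CH_{0}(Y)_{\wedge}$.
Thus $a=sf_{*}(mb)$ comes from $\CH_{0}(X)_{\wedge}$, which proves (7).

Let $\hat z\in\Pi$ be orthogonal to $\Br(X)$. Then $f_{*}\hat z$ comes
from an element of $\CH_{0}(Y)_{\wedge}$, which we write as
$y+N\hat y$ with $y\in\CH_{0}(Y)$. Subtracting $s(\hat y)$ from
$\hat z$, we may assume that $f_{*}\hat z=y$. Choose
$z_{v}\in\CH_{0}'(X_{v})$ congruent to $\hat z_{v}$ modulo $mN^{2}$.
Then $f_{*}z_{v}=y+mN^{2}e_{v}$ for some $e_{v}\in\CH_{0}'(Y_{v})$.
Replace $z_{v}$ by $z_{v}-mNs(e_{v})$. Now $(y,(z_{v}))\in\Sel(f)$, and
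$\hat z-(z_{v})$ comes from $\CH_{0}(X)_{\wedge}$ by (7).

Consequently, the subgroup of $\Sel(f)$ orthogonal to $\Br(X)$ maps onto
$\s H(X)$. Again by (7), a pair which is global modulo $mN$ maps to
zero. The result now follows from Theorem 5.3.
\end{proof}

\begin{corollary} In each of the following cases, {\rm (F)} and
{\rm (B)} hold. Thus the sequence of Theorem 1.1 is exact, and $X$
satisfies {\rm (E)} if $Y$ does.
\begin{itemize}
\item[(a)] $X=Y\times Z$, where $Z$ is rationally connected and
satisfies {\rm (E)} over every finite extension of $K$.
\item[(b)] $f$ is a quadric bundle whose fibres over the points of
codimension one have rank at least $3$.
\item[(c)] $f$ is a flat family of plane conics, and the class
$\gamma_{0}\in\Br(K(Y))$ of its generic fibre ramifies along at most
one prime divisor.
\end{itemize}
\end{corollary}
\begin{proof} If all fibres in codimension one are geometrically
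integral and $B\subset\Br(X)$, then (B2) holds with $\gamma=0$. In case
(a), take for $B$ a finite subgroup of $\Br(Z)$ which maps onto
$\Br(Z)/\Br(K)$. It maps onto $\Br(Z_{L})/\Br(L)$ whenever $L$ is
linearly disjoint from a certain finite extension of $K$ [12,
Proposition 3.1.1], and this gives (B1).

Smooth quadrics satisfy (E) and have only constant Brauer classes, so we
take $B=0$ in cases (b) and (c). In case (c), the only families
$(\chi_{\Delta})$ which satisfy the hypothesis of (B2) are $0$ and
$\partial\gamma_{0}$, and $f^{*}\gamma_{0}=0$.
\end{proof}

Our last application returns to the semiabelian varieties of [4] and
[6].

\begin{corollary} Let $G$ be an extension of an abelian variety $A$ by a
torus $R$ over $K$, and let $P$ be a torsor under $G$. If the $A$-torsor
$Y=P/R$ satisfies {\rm (E)}, then so does every smooth projective
compactification of $P$.
\end{corollary}
\begin{proof} Since (E) is a birational invariant [22, Remarques 1.1],
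we may take $X=P\times^{R}R^{c}$, where $R^{c}$ is a smooth projective
equivariant compactification of $R$. Then $f\colon X\ra Y$ is smooth,
and (F) holds. The lattice $\s F=\Pic\overline{R^{c}}$ is flasque [2],
and it fits into an exact sequence
$$
0\ra\widehat R\ra\s D\ra\s F\ra0,
$$
where $\s D$ is the group of boundary divisors. Up to sign, the
extension $0\ra\Pic\overline Y\ra\Pic\overline X\ra\s F\ra0$ is the
push-out of this one along the map $\widehat R\ra
A^{*}(\overline K)\subset\Pic\overline Y$ defined by $G$. Hence the
coboundary $H^{1}(K,\s F)\ra H^{2}(K,\Pic\overline Y)$ factors through
$H^{2}(K,A^{*})$. The latter group injects into
$\bigoplus_{v\ \rm real}H^{2}(K_{v},A^{*})$ [15, Theorem I.6.26(c)],
while $H^{1}(\br,\s F)=0$ because $\s F$ is flasque. So the coboundary
vanishes.

As $H^{3}(K,\overline K^{*})=0$, some finite group $B$ of algebraic
classes in $\Br(X)$ maps onto $H^{1}(K,\s F)$. If $t\in Y(L)$ and $L$ is
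linearly disjoint from the splitting field of $\s F$, then
$\Br(X_{t})/\Br(L)=H^{1}(L,\s F)=H^{1}(K,\s F)$. Thus (B) holds, and
Theorem 5.5 applies.
\end{proof}

\begin{remark} The sequence of Theorem 1.1 can fail to be exact without
(B). Let $Y$ be geometrically rational, with a point $y\in Y(K)$, and
let $R$ be the torus dual to $\Pic\overline Y$. Suppose that
$\Sha^{1}(K,R)$ contains an element $\xi\neq0$. Let $P\ra Y$ be the
universal torsor whose fibre at $y$ has class $\xi$, and put
$X=P\times^{R}R^{c}$. Then $y$ lifts to $P(K_{v})$ for every $v$, and
$\Br(X)$ comes from $\Br(K)$ [3, Th\'eor\`eme 2.1.2]. We thus obtain an
element of $\Sel(f)$ which is orthogonal to $\Br(X)$. However,
evaluation of $P$ defines a map $\CH_{0}(Y)\ra H^{1}(K,R)$ which kills
$f_{*}\CH_{0}(X)$ and sends $y$ to $\xi$. So $y$ does not lift to
$\CH_{0}(X)$. To prove (E) for this $X$, one would have to change $y$ by
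a class which the completions of $K$ do not detect, and (E) for $Y$ does
not assert that such a class exists.
\end{remark}

\end{document}
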